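\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}

\begin{document}

\title[Small fractional parts of quadratic polynomials]{Small fractional parts of systems of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,f_2$ be real polynomials of degree at most two that vanish at $0$. We prove that
\[
\min_{1\le n\le N}\max\{\|f_1(n)\|,\|f_2(n)\|\}\ll_\epsilon N^{-\sigma+\epsilon},\qquad \sigma=\frac{\sqrt{141}-9}{12}=0.2395\ldots.
\]
The previous exponent was $2/11$, and square-root cancellation in every Weyl sum would give $1/4$. The proof applies real and $p$-adic determinant methods to the frequencies at which the Weyl sums are large. For $h\ge3$ polynomials we obtain the exponent $3/(11h)$, which also improves the known bounds.
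\end{abstract}

\maketitle

\section{Introduction}

Write $\|\cdot\|$ for the distance to the nearest integer. The problem of making $\|\alpha n^2\|$ small with $1\le n\le N$, uniformly in $\alpha\in\R$, goes back to a paper of Hardy and Littlewood \cite{HL} from 1914. Heilbronn \cite{He} obtained the bound $O(N^{-1/2+\epsilon})$, and Zaharescu \cite{Za} replaced $1/2$ by $4/7$.

Now take $h$ real polynomials $f_i(n)=\alpha_in^2+\beta_in$. One seeks an exponent $\sigma$ such that
\begin{equation}\label{main}
\min_{1\le n\le N}\ \max_{1\le i\le h}\|f_i(n)\|\ll_{h,\epsilon}N^{-\sigma+\epsilon}
\end{equation}
for every $\epsilon>0$, uniformly in the coefficients. For two monomials, Danicic \cite{Da} obtained $\sigma=1/8$ and Liu \cite{Li} obtained $1/7$. Schmidt's lattice method \cite{Sc} gave $\sigma=1/(h^2+h)$ for $h$ monomials, and Baker extended this to arbitrary $\beta_i$ (see \cite{Ba}). Sch\"affer \cite{Sf} reached $2/11$ for $h=2$, and Baker \cite{Ba2} reached $1/(h^2+h-\frac12)$ for $h\ge3$. Maynard \cite{Ma} showed that one can take $\sigma=c/h$ with an absolute $c>0$, and Lau \cite{La} gave the value $c=1/21$.

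Random coefficients show that $\sigma\le1/h$. The natural analogue of Heilbronn's theorem is $\sigma=1/(2h)$. Indeed, detecting the inequalities $\|f_i(n)\|\le1/H$ requires about $H^h$ Weyl sums, and these typically have size $N^{1/2}$. Our main result comes within $0.011$ of this value when $h=2$.

\begin{te}\label{T1}
When $h=2$, the bound \eqref{main} holds with
\[
\sigma=\frac{\sqrt{141}-9}{12}=0.2395\ldots.
\]
\end{te}

Sch\"affer's exponent is $2/11=0.1818\ldots$, and we know of no better earlier result even when $\beta_1=\beta_2=0$. We do not reach $1/4$, and the best possible exponent remains unknown. Our second theorem concerns larger systems.

\begin{te}\label{T2}
For every $h$, the bound \eqref{main} holds with $\sigma=3/(11h)$. When $\beta_1=\dots=\beta_h=0$, it holds with $\sigma=2/(7h)$.
\end{te}

For all $h\ge3$, the exponent $3/(11h)$ exceeds both Baker's $1/(h^2+h-\frac12)$ and Lau's $1/(21h)$. Thus the two theorems together improve the known exponent for every $h\ge2$. We add an observation about a single monomial.

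\begin{te}\label{T3}
Let $\frac12\le\vartheta<1$, and suppose that no Dirichlet $L$-function has a zero with real part greater than $\vartheta$. Then
\[
\min_{1\le n\le N}\|\alpha n^2\|\ll_{\vartheta,\epsilon}N^{-2/3+\epsilon}
\]
uniformly in $\alpha\in\R$.
\end{te}

The hypothesis, with $\vartheta=7/8$, is contained in the main theorem of the recent preprint \cite{OA}. The construction behind Theorem \ref{T3} is essentially that of Zaharescu \cite{Za}, who obtained the exponent $2/3$ for infinitely many $n$, and we claim no new idea there. Theorems \ref{T1} and \ref{T2} do not use \cite{OA}.

Section 2 sets up the problem for general lattices and describes the strategy. Section 3 contains two lemmas on rational approximations, of which the second is the main new ingredient. The three theorems are proved in Sections 4, 5 and 6, and the Fourier analysis is placed in Appendix A. We write $e(z)=e^{2\pi iz}$, and $|\cdot|$ denotes Euclidean length or cardinality. Implied constants may depend on the dimension and on fixed parameters such as $\epsilon$ and $\delta$, but never on the coefficients or the lattice. We use the divisor bound $\tau(n)\ll n^\delta$ freely.

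\section{Outline of the proof}

Let $\Pi$ be a full lattice in a Euclidean space of dimension $h$, let $\Pi^*$ be its dual, and put $D=D(\Pi)=1/\det\Pi$. We call $\Pi$ \emph{fine} if its vectors of length at most $1$ span the space. In that case $D\ge1$. Recall that if the points of a lattice $\Gamma$ in a symmetric convex body $\mathcal K$ span the ambient space, then
\begin{equation}\label{count}
|\Gamma\cap\mathcal K|\ll\operatorname{vol}(\mathcal K)/\det\Gamma .
\end{equation}
In particular, a fine lattice has $O(D)$ points of length $O(1)$.

For vectors $\alpha,\beta$ and $f(n)=n^2\alpha+n\beta$, let $\nu(f,\Pi)$ be the least $n\ge1$ with $\operatorname{dist}(f(n),\Pi^*)\le1$. We write $\cP(h,\kappa)$ for the assertion that
\begin{equation}\label{P}
\nu(f,\Pi)\ll D^{\kappa+\epsilon}
\end{equation}
for every $\epsilon>0$, every fine lattice of rank at most $h$, and every $f$. We write $\cP_0(h,\kappa)$ for the same assertion restricted to $\beta=0$. Both are trivial when $h=0$.

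If $\Pi=H^{-1}\Z^h$ and $f=H(f_1,\dots,f_h)$, then $D=H^h$, and $n=\nu(f,\Pi)$ satisfies $\|f_i(n)\|\le1/H$ for all $i$. Hence \eqref{P} for these lattices gives \eqref{main} with $\sigma=1/(\kappa h)$.

Replacing $(f,\Pi)$ by $(Cf,C^{-1}\Pi)$ with $C\ge1$ does not decrease $\nu$. So to prove \eqref{P} we may assume that $D$ is large, put $N=D^{\kappa+\epsilon}$, and derive a contradiction from $\nu(f,\Pi)>N$. The starting point is the following standard consequence of that inequality, which is proved in Appendix A.

\begin{lem}\label{fourier}
Let $\Pi$ be fine, let $\delta>0$, and let $N\ge D$ be large in terms of $h$ and $\delta$. Suppose that $\nu(f,\Pi)>N$. Then there are a real number $Q$ and a set $A\subset\Pi\setminus\{0\}$ of vectors of length $O_h(1)$ such that
\begin{equation}\label{size}
1\le Q\le D^2N^\delta,\qquad |A|\ge Q^{1/2}N^{-\delta},
\end{equation}
and such that each $\xi\in A$ has coprime integers $q_\xi,a_\xi$ with
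\begin{equation}\label{rel}
1\le q_\xi\le Q,\qquad |q_\xi\,\xi\cdot\alpha-a_\xi|\le QN^{-2},\qquad \|q_\xi\,\xi\cdot\beta\|\le QN^{-1}.
\end{equation}
\end{lem}

If many of the $q_\xi$ coincide, we restrict $n$ to multiples of a suitable integer. This removes the component of $f(n)$ in the span of the corresponding vectors and leaves a problem of smaller rank. The descent is due to Schmidt \cite{Sc}, and its use with many relations at once is due to Maynard \cite{Ma}. In the form given in Lemma \ref{descent} it is efficient enough for every $\kappa\ge2$. The difficulty is therefore to show that many denominators do coincide.

When $h=2$, each relation \eqref{rel} gives a rational point very close to a fixed real line. A real determinant estimate puts the points over a short interval on a bounded number of algebraic curves. A $p$-adic estimate for the same determinant shows that only boundedly many curves can be rich in points over any one interval. Merging intervals, we find that boundedly many curves contain almost all of the points. Curves of degree at least two contain few of them. On a rational line, all the denominators divide one integer.

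For general $h$ we instead add several relations together, as Maynard and Lau do. Our gain there comes from allowing sums whose denominators are too large for the resulting fraction to be uniquely determined, and from a sharper treatment of common factors.

\section{Relations with a common denominator}

\begin{lem}\label{descent}
Let $\kappa\ge1$ and $\delta>0$. Assume $\cP(h-1,\kappa)$, or assume $\cP_0(h-1,\kappa)$ and $\beta=0$. Let $\Pi$ be fine of rank $h$, and let $N\ge D$ be large. Suppose that $q$ is an integer with $1\le q\le Q$, and that
\begin{equation}\label{common}
\|q\,\xi\cdot\alpha\|\le QN^{-2},\qquad\|q\,\xi\cdot\beta\|\le QN^{-1}
\end{equation}
for all $\xi$ in a set $A\subset\Pi\setminus\{0\}$ of $G\ge1$ vectors of length $O(1)$. If
\begin{equation}\label{gain}
Q(D/G)^\kappa\le N^{1-\delta},
\end{equation}
then $\nu(f,\Pi)\le N$.
\end{lem}

\begin{proof}
Let $V$ be the span of $A$, of dimension $r\ge1$, and let $\pi,\pi'$ be the orthogonal projections onto $V,V^\perp$. Put $\Pi_V=\Pi\cap V$ and $D_V=1/\det\Pi_V$. The lattice $\Pi'=\pi'\Pi$ is fine in $V^\perp$, its dual is $\Pi^*\cap V^\perp$, and $D(\Pi')=D/D_V\ge1$.

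Let $J$ be the index in $\Pi_V$ of the lattice generated by $A$. Choose $\xi_1,\dots,\xi_r\in A$ to maximize $\Omega=|\xi_1\wedge\dots\wedge\xi_r|$, and note that $\Omega\ll1$. In this basis of $V$, every element of $A$ has coordinates in $[-1,1]$. Hence \eqref{count} gives
\begin{equation}\label{Gbound}
G\ll\Omega D_V/J\ll D_V\le D.
\end{equation}

Let $\gamma\in\{\alpha,\beta\}$, and let $b_\xi$ be an integer nearest to $q\,\xi\cdot\gamma$. The points $(\xi,b_\xi)$ of $\Pi_V\times\Z$, for $\xi\in A$, lie in a symmetric convex body of volume $O(Q/N)$. If they spanned $V\times\R$, then \eqref{count} would give $G\ll DQ/N$. By \eqref{Gbound} this would imply $N\ll Q(D/G)^\kappa$, contrary to \eqref{gain}. So there is $u\in V$ with $b_\xi=\xi\cdot u$ for all $\xi\in A$.

The vector $Ju$ lies in the dual of $\Pi_V$. Since $\Pi_V$ is a direct summand of $\Pi$, we have $Ju=\pi\lambda_\gamma$ for some $\lambda_\gamma\in\Pi^*$. Put $\gamma'=qJ\gamma-\lambda_\gamma$. Then $|\xi_i\cdot\gamma'|=J\|q\,\xi_i\cdot\gamma\|$, and Cramer's rule yields
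\[
|\pi\alpha'|\ll\frac{JQ}{\Omega N^2},\qquad|\pi\beta'|\ll\frac{JQ}{\Omega N}.
\]
For every integer $m$, the vector $g(m)=qJm^2\alpha'+m\beta'$ is congruent to $f(qJm)$ modulo $\Pi^*$. If $\beta=0$, we take $\lambda_\beta=0$, so that $g$ has no linear term.

Apply the hypothesis on smaller ranks to the polynomial $2\pi'g$ and the lattice $\frac12\Pi'$. We obtain $m$ with
\[
1\le m\ll(D/D_V)^\kappa N^{\delta/2},\qquad\operatorname{dist}(\pi'g(m),\Pi^*\cap V^\perp)\le\tfrac12 .
\]
By \eqref{Gbound} and \eqref{gain}, the quantity $X=mJQ/(\Omega N)$ satisfies
\[
X\ll\Bigl(\frac D{D_V}\Bigr)^{\kappa}\frac{D_V}{G}\,QN^{\delta/2-1}\ll\Bigl(\frac DG\Bigr)^\kappa QN^{\delta/2-1}\le N^{-\delta/2}.
\]
We have $|\pi g(m)|\ll X^2+X$ and $qJm\ll XN$. For large $N$, the integer $n=qJm$ is therefore at most $N$ and satisfies $\operatorname{dist}(f(n),\Pi^*)\le1$.
\end{proof}

The next lemma produces a common denominator in rank two. Fix integers $d\ge1$ and $s\ge3d$. For $0\le i\le d$ put $n_i=s+1-i$, and define
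\begin{equation}\label{MBL}
M=\sum_{i=0}^dn_i,\qquad B=\sum_{i=0}^din_i,\qquad L=\sum_{i=0}^d\binom{n_i}2 .
\end{equation}
The $n_i$ decrease and exceed $2d$, so $2B\le dM\le L$. In the rest of this section, constants may depend on $d$ and $s$.

\begin{lem}\label{planar}
Let $\theta\in\R^2$, let $H,Q,P\ge1$ and $\eta>0$, and suppose that
\begin{equation}\label{hyp}
Q^{dM-B}\eta^BP^L\le1 .
\end{equation}
Consider the triples $(\xi,q,a)\in\Z^2\times\Z\times\Z$ with
\[
0<|\xi|\le H,\qquad1\le q\le Q,\qquad(q,a)=1,\qquad|q\,\xi\cdot\theta-a|\le\eta .
\]
For every $\delta>0$, one can remove
\[
O\bigl((HQ)^\delta H^2/P+P(Q^2H^2\eta)^{1/3}\bigr)
\]
of these triples so that $q$ takes $O((HQ)^\delta)$ values on the rest.
\end{lem}

We prepare for the proof with a determinant estimate and two propositions. The real determinant method originates with Bombieri and Pila \cite{BP}; for its use with rational points near a curve, see Huxley \cite{Hu} and Heath-Brown \cite{HB2}. The divisibility argument in Proposition \ref{cluster} is that of Heath-Brown's $p$-adic method \cite{HB1}.

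Put $Z=3HQ$ and $\cL=\log Z$. Translating $\theta$ by an integer vector changes only $a$, so we assume that $\theta\in[0,1)^2$. Since $dM-B\ge B$, the hypothesis \eqref{hyp} gives $Q\eta\le1$. For fixed $\xi$, the pairs $(q,a)$ are primitive points in a parallelogram of area at most $4$. By \eqref{count}, each $\xi$ therefore occurs in $O(1)$ triples.

For now we consider only triples in which $\xi=(\xi_1,\xi_2)$ is primitive and $|\xi_1|\le\xi_2$. Such a triple is determined by
\[
(x,y)=\Bigl(\frac{\xi_1}{\xi_2},\frac a{q\xi_2}\Bigr)\in[-1,1]\times[-3,3],
\]
and we reserve the word \emph{point} for these pairs. A point lies \emph{over} an interval $I$ if $x\in I$.

Let $\cV\subset\Q[x,y]$ be the span of the $M$ monomials $x^jy^i$ with $i\le d$ and $i+j\le s$. The \emph{row} of a point is the integer vector with entries $q^d\xi_2^sx^jy^i$. Let $\Delta$ be the determinant of the rows of $M$ points over an interval $I$ of length $\ell$, and fix $x_0\in I$. Replacing $x^jy^i$ by $(x-x_0)^j(y-\theta_1x-\theta_2)^i$ is a unitriangular change of basis of $\cV\otimes\R$. After this change, the entries in column $(i,j)$ have absolute value at most $Q^{d-i}\eta^iH^{s-i}\ell^j$. Multiplying these bounds and using \eqref{hyp}, we get
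\begin{equation}\label{det}
|\Delta|\ll Q^{dM-B}\eta^B(H^2\ell)^L\le(H^2\ell/P)^L .
\end{equation}

A \emph{curve} will mean an irreducible polynomial $F\in\Z[x,y]$, taken up to sign, with $\deg F\le s$, with $\deg_yF\ge1$, and with coefficients bounded by $Z^{C_0}$. Here $C_0$ is a sufficiently large constant.

\begin{prop}\label{cluster}
Suppose that a set of $T\ge C_1\cL^2$ points lies on a curve $F$, where $C_1$ is a sufficiently large constant. Then there are a prime $p\gg T$ and a subset of $s^2+1$ of these points, with coordinates in $\Z_p$, that has the following property. For any $m$ points $(x_j,y_j)$ of the subset and any $\Phi_1,\dots,\Phi_m\in\Z[x,y]$,
\[
\det\bigl(\Phi_i(x_j,y_j)\bigr)\in p^{m(m-1)/2}\,\Z_p .
\]
\end{prop}

We call such a subset a \emph{cluster}.

\begin{proof}
By B\'ezout's theorem, $F_y=\partial F/\partial y$ vanishes at no more than $s^2$ of the points. At any other point, $(q\xi_2)^sF_y(x,y)$ is a non-zero integer multiple of $q\xi_2$ of size $Z^{O(1)}$, so it has $O(\cL)$ prime factors.

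Put $c=1/(4s(s^2+1))$. The interval $[cT,2cT]$ contains $\gg T/\log T\gg C_1^{1/2}\cL$ primes. By averaging, one of these primes $p$ fails to divide the above integer for at least $T/2$ points. Those points are $p$-integral, and they reduce modulo $p$ to zeros of $F$ at which $F_y\ne0$. There are at most $sp$ such zeros. Hence at least $T/(2sp)\ge s^2+1$ points have the same reduction. We take $s^2+1$ of them as our subset.

Let $(x_0,y_0)$ belong to the subset. Since $F_y(x_0,y_0)$ is a $p$-adic unit, there is $\varphi\in\Z_p[[t]]$ with $\varphi(0)=y_0$ and $F(x_0+t,\varphi(t))=0$. By the uniqueness in Hensel's lemma, $y_j=\varphi(t_j)$, where $t_j=x_j-x_0\in p\Z_p$. Expand each $\Phi_i(x_0+t,\varphi(t))$ in powers of $t$. The determinant becomes a convergent $\Z_p$-linear combination of determinants $\det(t_j^{k_i})$ with distinct exponents $k_i\ge0$. Each of these is divisible by $p^{0+1+\dots+(m-1)}$.
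\end{proof}

\begin{prop}\label{repel}
Suppose that each of $d+1$ distinct curves contains at least $T$ points over one interval of length $\ell$. Then $T\ll\cL^2+H^2\ell/P$.
\end{prop}

\begin{proof}
We may assume that $T\ge C_1\cL^2$. Call the curves $F_0,\dots,F_d$. On $F_j$ choose a cluster over the interval, with prime $p_j\gg T$.

Let $1\le j\le d+1$. By B\'ezout's theorem, an element of $\cV$ that vanishes on the first $j$ clusters is divisible by $F_0\cdots F_{j-1}$. The quotient has total degree at most $s-j$, and degree at most $d-j$ in $y$. Such elements therefore form a space of dimension at most $n_j+\dots+n_d$, an empty sum being zero. It follows that the rows of the first $j$ clusters have rank at least $n_0+\dots+n_{j-1}$.

Choose a basis of $\Q^M$ from these rows greedily, taking the clusters in order. Say that $m_j$ of the chosen rows come from the cluster on $F_j$. Then the sums $e_j=\sum_{i\le j}(m_i-n_i)$ are non-negative, and $e_d=0$. Convexity and partial summation give
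\[
\sum_{j=0}^d\binom{m_j}2-L\ge\sum_{j=0}^d(n_j-\tfrac12)(m_j-n_j)=e_0+\dots+e_{d-1}\ge0 .
\]
The determinant $\Delta$ of the chosen rows is a non-zero integer. In its Laplace expansion along the $d+1$ blocks of rows, each term is divisible by $\prod_jp_j^{m_j(m_j-1)/2}$. Hence $|\Delta|\ge(\min_jp_j)^L\gg T^L$, and the result follows from \eqref{det}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{planar}]
Bisect $[-1,1]$ repeatedly, stopping as soon as the intervals have length at most $c_0P/H^2$. Here $c_0>0$ is a constant so small that \eqref{det} forces $\Delta=0$ over such an interval. The resulting tree has $O(\cL)$ levels and $O(1+H^2/P)$ intervals. We attach at most $d$ curves to each interval, and discard some points as we go.

Over a shortest interval, the rows have rank less than $M$. By Cramer's rule, some non-zero element of $\cV$ with integer coefficients of size $Z^{O(1)}$ vanishes at all the points there. Its irreducible factors also have coefficients of size $Z^{O(1)}$. At most $d$ of them involve $y$, and we attach these to the interval. The other factors account for $O(1)$ points, which we discard.

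A longer interval $I$, of length $\ell$, inherits at most $2d$ curves from its two halves. If there are more than $d$, keep the $d$ curves that contain the most points over $I$. Then discard the points over $I$ that lie on none of the retained curves. By Proposition \ref{repel}, the number of newly discarded points is $O(\cL^2+H^2\ell/P)$. Summing over the tree, we find that all but $O(\cL^2(1+H^2/P))$ points lie on the at most $d$ curves attached to $[-1,1]$.

Consider one of these curves. If it is a line $ux+vy+w$, then $v\ne0$ and $u\xi_1+va/q+w\xi_2=0$. Thus $q\mid v$, which leaves $O(Z^\delta)$ values of $q$. Suppose instead that it has degree at least two and contains $T\ge C_1\cL^2$ points. By B\'ezout's theorem, a cluster on it contains three points that are not collinear. The determinant of their vectors $(q\xi_1,q\xi_2,a)$ is non-zero, and is divisible by $p^3$ by Proposition \ref{cluster}. Replacing $a$ by $a-q\,\xi\cdot\theta$ shows that this determinant is $O(Q^2H^2\eta)$. Hence $T\ll(Q^2H^2\eta)^{1/3}$.

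The other primitive vectors $\xi$ are handled by changing the sign of $(\xi,a)$ and by interchanging coordinates. Any $O(\cL^2)$ triples may be kept, since they contribute only $O(Z^\delta)$ values of $q$. We conclude that, after the removal of
\begin{equation}\label{prim}
O\bigl(\cL^2H^2/P+(Q^2H^2\eta)^{1/3}\bigr)
\end{equation}
triples, those with $\xi$ primitive have $O(Z^\delta)$ values of $q$.

In general, write $\xi=g\xi_0$ with $\xi_0$ primitive and $g\ge1$. Group the triples according to the power of two $R\ge1$ for which $R/2<g\le R$. There are $O(\cL)$ groups. Those with $R>P$ contain $\ll\sum_{g>P/2}H^2/g^2\ll H^2/P$ triples in all, and we remove them.

Suppose that $R\le P$, and write $a/(qg)=a_0/q_0$ in lowest terms with $q_0\ge1$. Then
\[
q\mid q_0,\qquad q_0\le RQ,\qquad|\xi_0|\le2H/R,\qquad|q_0\,\xi_0\cdot\theta-a_0|\le\eta .
\]
Each $(\xi_0,q_0,a_0)$ arises from at most $R$ triples of the group. Since $L\ge dM$, the hypothesis \eqref{hyp} also holds with $(2H/R,RQ,P/R)$ in place of $(H,Q,P)$. By \eqref{prim}, we may remove $O(\cL^2H^2/P+R(Q^2H^2\eta)^{1/3})$ triples of the group and leave $O(Z^\delta)$ values of $q_0$. These give $O(Z^{2\delta})$ values of $q$. Summing over $R$ and renaming $\delta$ completes the proof.
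\end{proof}

\section{Proof of Theorem \ref{T1}}

The descent requires the case of rank one. This case is classical (see \cite{Sc,Ba}), but it follows quickly from our lemmas.

\begin{prop}\label{one}
The assertion $\cP(1,2)$ holds.
\end{prop}

\begin{proof}
Let $\Pi=D^{-1}\Z$ with $D$ large, put $N=D^{2+\epsilon}$, and suppose that $\nu(f,\Pi)>N$. Apply Lemma \ref{fourier} with $\delta$ small in terms of $\epsilon$, and write $\xi=g/D$ for $\xi\in A$. The integer points $(q_\xi g,a_\xi)$ lie in a symmetric parallelogram of area $O(DQ^2N^{-2})$.

If these points span $\R^2$, then \eqref{count} and the divisor bound give
\[
|A|\ll DQ^2N^{\delta-2}\le Q^{1/2}D^4N^{3\delta-2},
\]
contrary to \eqref{size}. So the fractions $a_\xi/(q_\xi g)$ are all equal. Every $q_\xi$ divides their common reduced denominator, which is $O(QD)$. Thus $G\ge Q^{1/2}N^{-2\delta}$ elements of $A$ share a value of $q_\xi$. Since $Q(D/G)^2\le D^2N^{4\delta}\le N^{1-\delta}$, Lemma \ref{descent} gives a contradiction.
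\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Put
\[
k=\frac{15+\sqrt{141}}6,\qquad\kappa=\frac{2k-1}{k-2/3}=\frac{9+\sqrt{141}}{10}.
\]
Then $k^2-k+\frac13=4k-2$ and $\kappa>2$, and $1/(2\kappa)$ is the exponent in the theorem. Take $s=\lfloor kd\rfloor$ in \eqref{MBL}. As $d\to\infty$,
\[
M\sim(k-\tfrac12)d^2,\qquad B\sim\tfrac12(k-\tfrac23)d^3,\qquad L\sim\tfrac12(k^2-k+\tfrac13)d^3 .
\]
Hence $dM/B\to\kappa$ and $L/B\to2\kappa$. Given $\epsilon>0$, fix $d$ so that
\begin{equation}\label{ratio}
dM/B\le\kappa+\epsilon/2,\qquad L/B\le2\kappa+\epsilon .
\end{equation}
Then take $\delta$ small in terms of $\epsilon$.

It suffices to prove \eqref{P} for $\Pi=D^{-1/2}\Z^2$ with $D$ large. Put $N=D^{\kappa+\epsilon}$, suppose that $\nu(f,\Pi)>N$, and take $A$ and $Q$ from Lemma \ref{fourier}. The triples $(D^{1/2}\xi,q_\xi,a_\xi)$ with $\xi\in A$ are of the kind considered in Lemma \ref{planar}, with
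\[
\theta=D^{-1/2}\alpha,\qquad H\asymp D^{1/2},\qquad\eta=QN^{-2}.
\]
Choose $P=DQ^{-1/2}N^{3\delta}$, which is at least $1$ by \eqref{size}. By \eqref{ratio}, the $B$-th root of the left side of \eqref{hyp} is
\[
Q^{dM/B}P^{L/B}N^{-2}\le(QP^2)^{\kappa+\epsilon/2}N^{-2}=(D^2N^{6\delta})^{\kappa+\epsilon/2}N^{-2}\le1 .
\]
So Lemma \ref{planar} applies. We use it with a sufficiently small exponent in place of $\delta$. The number of triples removed is
\[
\ll N^\delta D/P+P(Q^3DN^{-2})^{1/3}=Q^{1/2}N^{-2\delta}+Q^{1/2}N^{3\delta}(D^2/N)^{2/3}.
\]
Since $\kappa>2$, this is $o(|A|)$ by \eqref{size}. On the remaining triples, $q_\xi$ takes $O(N^\delta)$ values. Hence $G\ge\max\{1,Q^{1/2}N^{-3\delta}\}$ elements of $A$ share a denominator, and
\[
Q(D/G)^\kappa\le D^\kappa Q/G^2\le D^\kappa N^{6\delta}\le N^{1-\delta}.
\]
Proposition \ref{one} and Lemma \ref{descent} now give $\nu(f,\Pi)\le N$, a contradiction.
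\end{proof}

\section{Proof of Theorem \ref{T2}}

In this section $\kappa=11/3$, or else $\kappa=7/2$ and $\beta=0$. Given $\epsilon>0$, choose $\omega$ small in terms of $\epsilon$, and then $\delta$ small in terms of $\omega$. The next proposition takes the place of Lemma \ref{planar}. The extraction of a popular common divisor and the addition of relations in its proof follow Maynard \cite[Section 7]{Ma}; see also \cite{La}.

\begin{prop}\label{energy}
Let $\Pi$ be fine with $D$ large, put $N=D^{\kappa+\epsilon}$, and suppose that $\nu(f,\Pi)>N$. Then there are an integer $q$, a real number $Q'\ge q\ge1$, and a set of $G\ge1$ non-zero vectors of $\Pi$ of length $O(1)$, such that $G^3\ge Q'N^{-4\omega}$ and \eqref{common} holds on this set with $Q'$ in place of $Q$.
\end{prop}

\begin{proof}
Take $A$ and $Q$ from Lemma \ref{fourier}, and note that $Q\le N$. Pass to a subset $A_1$ of size $\gg|A|/\log N$ on which $q_\xi$ lies in one dyadic interval. Choose a positive integer $q_0$ to maximize
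\[
q_0^\delta\,|\{\xi\in A_1:q_0\mid q_\xi\}|,
\]
and call the maximizing set $A_0$. For $\xi\in A_0$ write $q_\xi=q_0r_\xi$. By maximality,
\begin{equation}\label{popular}
|A_0|\ge Q^{1/2}N^{-3\delta},\qquad|\{\xi\in A_0:t\mid r_\xi\}|\le t^{-\delta}|A_0|\quad(t\ge1).
\end{equation}
Put $R=\max r_\xi$ and $Q_1=Q/R$, so that $r_\xi\ge R/2$ and $Q_1\ge q_0$. Let $b_\xi$ be an integer nearest to $q_\xi\,\xi\cdot\beta$. Then
\begin{equation}\label{approx}
\Bigl|q_0\,\xi\cdot\alpha-\frac{a_\xi}{r_\xi}\Bigr|\le\frac{2Q_1}{N^2},\qquad\Bigl|q_0\,\xi\cdot\beta-\frac{b_\xi}{r_\xi}\Bigr|\le\frac{2Q_1}N .
\end{equation}
The \emph{type} of $\xi$ consists of $r_\xi$ and the residues of $a_\xi,b_\xi$ modulo $r_\xi$.

If $R\le N^\omega$, then at least $|A_0|/R$ vectors share a denominator, and the proposition holds with $Q'=Q$. If some type contains more than $2Q_1^{1/3}$ vectors, subtract one of them from the others. By \eqref{approx}, the differences satisfy the proposition with $q=q_0$ and $Q'=4Q_1$. We assume that neither case occurs and derive a contradiction.

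Put $K=Q^{1/2}Q_1^{-1/3}=R^{1/2}Q_1^{1/6}$, so that $N^{\omega/2}<K\le DN^{\delta/2}$. Let $m$ be the least integer with $K^m\ge DN^\omega$. Then $2\le m\le1+1/\omega$.

By \eqref{popular} and the divisor bound, the proportion of pairs in $A_0^2$ with $(r_\xi,r_{\xi'})>N^\delta$ is $O(N^{-\delta^2/2})$. So for at least half of the tuples $(\xi_1,\dots,\xi_m)\in A_0^m$, we have $(r_i,r_j)\le N^\delta$ whenever $i\ne j$. Here $r_i=r_{\xi_i}$, and $a_i,b_i$ are defined similarly. We bound the number of these tuples from above in four steps.

First, the sum $\zeta=\xi_1+\dots+\xi_m$ takes $O(D)$ values. Fix $\zeta$. The fraction $\sum a_i/r_i$ has denominator at most $R^m$, and it lies within $2mQ_1N^{-2}$ of $q_0\,\zeta\cdot\alpha$. It therefore takes $O(1+U)$ values, where $U=R^{2m}Q_1N^{-2}$.

Second, fix this fraction and let $u$ be its reduced denominator. Put $t_i=\prod_{j\ne i}(r_i,r_j)\le N^{m\delta}$. Since $(a_i,r_i)=1$, we have $r_i\mid u\prod_{j\ne i}r_j$, and hence $r_i\mid ut_i$. There are thus $O(N^{2m^2\delta})$ choices for $(r_1,\dots,r_m)$. Once these are fixed, any two sets of numerators with the same sum of fractions satisfy $r_i\mid(a_i-a_i')t_i$. This leaves at most $N^{m^2\delta}$ choices for the residues of the $a_i$.

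Third, $\sum b_i/r_i$ is an integer multiple of $1/(r_1\cdots r_m)$ lying within $2mQ_1/N$ of $q_0\,\zeta\cdot\beta$. It takes $O(1+W)$ values, where $W=R^mQ_1/N$. When $\beta=0$, we may take $W=0$ instead. As before, each value leaves at most $N^{m^2\delta}$ choices for the residues of the $b_i$.

Finally, the types of all the $\xi_i$ are now known, and they allow $O(Q_1^{m/3})$ tuples. Comparing the total with $|A_0|^m/2$, and recalling that $\delta$ is small in terms of $\omega$, we obtain
\begin{equation}\label{expand}
K^m\ll DN^{\omega/2}(1+U)(1+W).
\end{equation}

Write $\lesssim$ for an inequality that holds up to a factor $N^{C\omega}$ with $C$ absolute. We have $K^{m-1}\lesssim D$, $Q\lesssim D^2$ and $R=K^2Q_1^{-1/3}\le K^2$. Since $m\ge2$, we also have $3m-2\le4(m-1)$. It follows that
\begin{gather*}
W\le K^{2(m-1)}Q/N\lesssim D^4/N,\\
DUK^{-m}\le DQK^{3m-2}/N^2\lesssim D^7/N^2,\\
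DWK^{-m}\le DK^mQ_1^{1/3}/N=DK^{m-1}Q^{1/2}/N\lesssim D^3/N .
\end{gather*}
Dividing \eqref{expand} by $K^m$ now gives
\[
1\ll N^{-\omega/2}+N^{C\omega}\Bigl(\frac{D^7}{N^2}+\frac{D^3}N+\frac{D^{11}}{N^3}\Bigr),
\]
where the last two terms in parentheses may be omitted when $\beta=0$. Since $N=D^{\kappa+\epsilon}$, this is false for small $\omega$ and large $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We prove $\cP(h,11/3)$ and $\cP_0(h,7/2)$ by induction on $h$. Suppose that $D$ is large and that $\nu(f,\Pi)>N=D^{\kappa+\epsilon}$. Since $\kappa\ge3$, the set given by Proposition \ref{energy} satisfies
\[
Q'(D/G)^\kappa\le D^\kappa N^{4\omega}\le N^{1-\omega}.
\]
Lemma \ref{descent} then gives $\nu(f,\Pi)\le N$, a contradiction. As noted in Section 2, the bound \eqref{main} follows with $\sigma=1/(\kappa h)$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T3}]
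Let $N$ be large and put $Q=N^{4/3}$. Dirichlet's theorem gives coprime $a,q$ with $1\le q\le Q$ and $|q\alpha-a|\le1/Q$. Under our hypothesis, the explicit formula \cite[Chapters 19 and 20]{Dav} gives
\[
\sum_{r\le x}\Lambda(r)\chi(r)=1_{\chi=\chi_0}\,x+O(x^\vartheta\log^2(qx))
\]
for every character $\chi$ modulo $q$ and every $x\ge2$. Take $x=N^\epsilon$, multiply by $\chi(a)$, and sum over the $O(\tau(q))$ real characters. The total is positive. So there is $r\le N^\epsilon$ with $\chi(ar)=1$ for every real $\chi$. This means that $a\equiv rt^2\pmod q$ for some integer $t$.

Put $Y=q^{1/2}Q^{1/4}\le N$. By Dirichlet's theorem again, there are integers $n,m$ with $1\le n\le Y$, $|m|\le q/Y$ and $tn\equiv m\pmod q$. Then $an^2\equiv rm^2\pmod q$, and hence
\[
\|\alpha n^2\|\le\frac{rq}{Y^2}+\frac{Y^2}{qQ}=(r+1)Q^{-1/2}\le2N^{-2/3+\epsilon}.\qedhere
\]
\end{proof}

\section*{Appendix A. Proof of Lemma \ref{fourier}}

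Take a non-zero real Schwartz function $\phi$ whose Fourier transform has compact support. After rescaling $\phi$, we may assume that $\psi(x)=(1-|x|^2)\phi(x)^2$ has positive integral. The transform $\widehat\psi$ has compact support, and $\psi\le0$ outside the unit ball. Fix a smooth $w\ge0$ of integral $1$, compactly supported in $(0,1)$, and put
\[
S(\xi)=\sum_nw(n/N)\,e(\xi\cdot f(n)).
\]
Since $\nu(f,\Pi)>N$, Poisson summation gives
\[
D^{-1}\sum_{\xi\in\Pi}\widehat\psi(\xi)S(\xi)=\sum_nw(n/N)\sum_{\lambda\in\Pi^*}\psi(f(n)+\lambda)\le0 .
\]
Now $\widehat\psi(0)S(0)\gg N$, and only $O(D)$ vectors $\xi$ contribute, all of length $O_h(1)$. By a dyadic decomposition, there are $T$ with $1\le T\ll D$ and a set $A$ of such vectors, all non-zero, with
\[
|A|\gg T/\log N,\qquad|S(\xi)|\ge N/T\quad(\xi\in A).
\]

Fix $\xi\in A$. By Dirichlet's theorem, $\xi\cdot\alpha=a/q+\gamma$ with $(a,q)=1$, $1\le q\le N$ and $|q\gamma|\le1/N$. Put $E=1+N^2|\gamma|$, so that $qE\le2N$. Poisson summation in residue classes modulo $q$ gives
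\[
S(\xi)=\frac Nq\sum_{b\in\Z}\ \sum_{r\bmod q}e\Bigl(\frac{ar^2+br}q\Bigr)\int w(u)\,e(\gamma N^2u^2+Y_bu)\,du ,
\]
where $Y_b=N(\xi\cdot\beta-b/q)$. The Gauss sum is $O(q^{1/2})$. The integral is $O(E^{-1/2})$ by the trivial bound and the second derivative test. When $|Y_b|\ge4E$, integration by parts shows that it is $O_j(|Y_b|^{-j})$ for every $j$.

The numbers $Y_b$ are spaced $N/q\ge1$ apart. So the terms with $|Y_b|>N^{\delta/4}E$ contribute $O(1/N)$, and there are $O(N^{\delta/4})$ other terms. At least one such term exists, because $|S(\xi)|\gg1$. Hence
\[
N/T\ll N^{1+\delta/4}(qE)^{-1/2},\qquad\|q\,\xi\cdot\beta\|\le qEN^{\delta/4-1}.
\]
It follows that
\[
q+N^2|q\,\xi\cdot\alpha-a|=qE\ll T^2N^{\delta/2},\qquad\|q\,\xi\cdot\beta\|\ll T^2N^{3\delta/4-1}.
\]
For large $N$, both \eqref{size} and \eqref{rel} hold with $Q=T^2N^{4\delta/5}$. \qed

\end{document}
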